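\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kos}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
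\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mmod}{mod}

\begin{document}

\title{Monotone Lagrangians in cotangent bundles of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

To a simply connected compact symmetric space $Q$ of rank $r$ and a constant $\tau>0$ we attach $2^r$ disjoint monotone Lagrangians in $T^*Q$, one for each face of the Weyl chamber. We prove that every closed Lagrangian brane with monotonicity constant $\tau$ and non-zero Floer cohomology, over any field, is non-displaceable from one of them. With rank one local systems, these Lagrangians split-generate the compact monotone Fukaya category, and identify it with the category of proper modules over chains on the based loop space. The generation statement is proved for all $Q$ in characteristic $2$, and in every characteristic for a class that contains the Lie groups, the spaces of rank one, and the complex and quaternionic Grassmannians. This extends and sharpens a theorem of Abouzaid and Diogo about spheres.

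\tableofcontents

\section{Introduction}

Let $Q$ be a closed simply connected manifold. Floer theory does not distinguish a closed exact Lagrangian in $T^*Q$ from the zero section \cite{FSS,AbNearby,Kragh}. New objects appear when one allows disks of positive area. Given $\tau>0$, call a closed Lagrangian $L\subset T^*Q$ {\em $\tau$-monotone} if
$$
[p\,dq|_L]=\tau\,\mu_L\in H^1(L;\R),
$$
where $\mu_L$ is the Maslov class. Equivalently, the area of each disk with boundary on $L$ is $\tau$ times its Maslov index. Closed exact Lagrangians have vanishing Maslov class \cite{Kragh}, so they are $\tau$-monotone for all $\tau$.

Abouzaid and Diogo \cite{AD} treated the case $Q=S^n$, $n\geq2$, over the complex Novikov field. They proved that the compact monotone Fukaya category is split-generated by the zero section, with bounding cochains, and by a family of Lagrangians $(S^1\times S^{n-1})_{\tau'}$, $\tau'>0$, with local systems. Hence a closed orientable spin monotone Lagrangian that has non-zero Floer cohomology for a unitary local system of rank one cannot be displaced from some member of this family, or from the zero section. An analogue for the closed quadric threefold was obtained recently by Brendel and Piccirilli \cite{BP}. We are not aware of such a theorem for any other cotangent bundle.

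In this paper $Q=G/K$ is any simply connected compact symmetric space. Write $\fg=\fk\oplus\fp$, let $\fa\subset\fp$ be a maximal abelian subspace, and let $r=\dim\fa$. The faces of the Weyl chamber in $\fa$ are indexed by the subsets $I\subset\{1,\dots,r\}$. Let $\rho_I\in\fa$ be the sum of the restricted roots that are positive on the face $I$, counted with their multiplicities $m_\alpha$ and normalized as in Section \ref{S:Lagr}. Using the moment map $\Psi\colon T^*Q\to\fg$, define
$$
L_{I,\tau}:=\Psi^{-1}(K\cdot\tau\rho_I).
$$
These are $2^r$ pairwise disjoint $\tau$-monotone Lagrangians, and $L_{\emptyset,\tau}$ is the zero section. In rank one, the other Lagrangian is swept out by a sphere in a cotangent fiber under the geodesic flow. For $Q=S^n$ this is the Polterovich Lagrangian $(S^1\times S^{n-1})_\tau$ of \cite{AF,OU,AD}.

A {\em brane} is a closed $\tau$-monotone Lagrangian with a local system of any finite rank, subject to the usual conditions for Floer theory, see Definition \ref{D:brane}. Let $\Gamma\subset\fa$ be the coroot lattice. Call $Q$ {\em even} if $m_\alpha\,\alpha(\beta)$ is even for all roots $\alpha$ and all $\beta\in\Gamma$. Part of our result uses the following condition on $Q$ and the coefficient field $\kk$:
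\begin{equation}\label{star}\tag{$*$}
\text{either $Q$ is even, or $\kk$ has characteristic $2$.}
\end{equation}
The even spaces include all Lie groups, all spaces of rank one, the complex and quaternionic Grassmannians, $SU(2n)/Sp(n)$, $SO(2n)/U(n)$, $E_6/F_4$, the two exceptional Hermitian spaces, and products of these. The space $SU(3)/SO(3)$ is not even.

\begin{theorem}\label{T:main}
Let $Q$ be a simply connected compact symmetric space and let $\kk$ be any field. Let $L\subset T^*Q$ be a $\tau$-monotone brane with $HF^*(L,L;\kk)\neq0$. Then there is an $I$ such that $L$ is not Hamiltonian-displaceable from $L_{I,\tau}$.

Furthermore, if $\kk$ is algebraically closed and \eqref{star} holds, then $HF^*(L,(L_{I,\tau},\chi);\kk)\neq0$ for some $I$ and some local system $\chi$ of rank one.
\end{theorem}

This is sharper than \cite{AD} already for spheres. The test Lagrangian has the same monotonicity constant as $L$, so only two Lagrangians are involved, and the zero section carries no bounding cochain. The field and the rank of the local system on $L$ are arbitrary, and in characteristic $2$ one needs neither an orientation nor a spin structure. Over the Novikov field our $\chi$ need not be unitary. This freedom takes the place of both the parameter $\tau'$ and the bounding cochains of \cite{AD}.

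Let $\F_\tau$ be the Fukaya category of $\tau$-monotone branes and let $F$ be a cotangent fiber. Put $\A=C_{-*}(\Omega Q;\kk)$, and denote by $\mmod_{pr}(\A)$ the category of $\A$-modules with finite dimensional cohomology. Modules are $\Z/2\Z$-graded, or ungraded in characteristic $2$.

\begin{theorem}\label{T:gen}
Suppose that $\kk$ is algebraically closed and that \eqref{star} holds. For every $\tau>0$, the category $\F_\tau$ is split-generated by the $2^r$ Lagrangians $L_{I,\tau}$, equipped with local systems of rank one. The Yoneda functor $L\mapsto CF^*(F,L)$ extends to a quasi-equivalence from the split-closed triangulated envelope of $\F_\tau$ to $\mmod_{pr}(\A)$.

Each $L_{I,\tau}$ supports non-zero objects. Since these Lagrangians are disjoint, none can be omitted, here or in Theorem \ref{T:main}.
\end{theorem}

\begin{proof}[Proof of the second part of Theorem \ref{T:main}]
An object orthogonal to a collection of split-generators is orthogonal to itself.
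\end{proof}

One would like to remove \eqref{star} from Theorem \ref{T:gen} as well, and we have not done so. When \eqref{star} fails, the $L_{I,\tau}$ need not be orientable, and we prove only the first part of Theorem \ref{T:main}.

Let us outline the argument. As in \cite{AD}, the Yoneda functor is full and faithful, and the task is to find enough geometric modules. We do not classify modules, nor do we compute the Floer modules completely. The ring $A=H_*(\Omega Q;\kk)$ is finite over a central subring $\kk[z_1,\dots,z_r]$. We show that the modules supported on $L_{I,\tau}$ account for every point of the spectrum of the center at which $z_i\neq0$ precisely for $i\in I$. The only holomorphic triangles that we count are constant; the rest is an estimate on actions. A separate algebraic argument shows that a proper module split-generates every proper module with the same support. For the first part of Theorem \ref{T:main}, we apply these results to the group $G$, which is always even, and pass to $T^*(G\times Q)$.

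\begin{remark}[Relation to Peterson's theorem]
For a Lie group, the decomposition of $\operatorname{Spec}A$ according to which $z_i$ vanish is the one in Peterson's description of the quantum cohomology of partial flag manifolds, proved by Lam and Shimozono \cite{LS}. Bae and Leung \cite{BL}, and Bae, Chow and Leung \cite{BCL}, identified a localization of $A$ with the Floer cohomology of a complete flag manifold. They use a Lagrangian correspondence and an action filtration, for Lie groups with any coefficients and for general symmetric spaces modulo $2$. Their theorem is the closest precedent for Proposition \ref{P:floer}, and it corresponds to the open face $I=\{1,\dots,r\}$. Generation requires all faces, and a proof that no point is missed. We do not use the results of these papers.
\end{remark}

The Lagrangians are studied in Section \ref{S:Lagr}. Section \ref{S:Fuk} fixes the Floer-theoretic setting and describes $A$. The Floer cohomology computation is in Section \ref{S:HF}, and Section \ref{S:supp} deduces the supports of the resulting modules. Section \ref{S:gen} is about generation of modules and proves Theorem \ref{T:gen}. Section \ref{S:any} completes the proof of Theorem \ref{T:main}.

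\section{Monotone Lagrangians in $T^*Q$}\label{S:Lagr}

\subsection{Roots}
We recall some standard facts, see \cite{Hel,Loos}. Take $G$ compact and simply connected, with an involution $\theta$ whose fixed group $K$ is then connected. Let $o\in Q$ be the base point, and identify $\fg$ with its dual using the Killing form. We write $gv$ for $\Ad_gv$, and $G_v$, $K_v$, $\fp_v$ for centralizers. Let $M$ be the centralizer of $\fa$ in $K$, and $W$ the Weyl group.

Normalize the restricted roots so that $\ad(v)^2=-\pi^2\alpha(v)^2$ on $\fk_\alpha\oplus\fp_\alpha$ for $v\in\fa$, and put $m_\alpha=\dim\fp_\alpha$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\fa^+$ the closed chamber. For $v,w\in\fa^+$,
\begin{equation}\label{E:lie}
Gv\cap\fp=Kv,\qquad \max_{g\in G}\langle gv,w\rangle=\langle v,w\rangle,\qquad K_v=K_v^0M .
\end{equation}
The lattice $\Gamma=\{v\in\fa:\exp v\in K\}$ is spanned by the coroots. It has a basis $\beta_1,\dots,\beta_r$, where $\beta_i=(2\alpha_i)^\vee$ if $2\alpha_i$ is a root and $\beta_i=\alpha_i^\vee$ otherwise. We have $M=M^0\exp(\Gamma)$, and $\exp\beta$ acts on $\fp_\alpha$ by $(-1)^{\alpha(\beta)}$. Therefore
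\begin{equation}\label{E:or}
\text{if $Q$ is even, then $M$ preserves the orientation of every $\fp_\alpha$.}
\end{equation}

The {\em open face} $I$ is the set where $\alpha_i>0$ for $i\in I$ and $\alpha_j=0$ for $j\notin I$. Let $\fa_I$ be its linear span, and $\Phi_I$ the set of roots that are positive on it. Put
$$
\rho_I=\sum_{\alpha\in\Phi_I}m_\alpha\alpha,\qquad \rho=\rho_{\{1,\dots,r\}},\qquad \Gamma_I^0=\bigoplus_{j\notin I}\Z\beta_j,\qquad\Gamma_I=\Gamma/\Gamma_I^0 .
$$
For $j\notin I$, the reflection in $\alpha_j$ permutes $\Phi_I$, so $\rho_I(\beta_j)=0$. For $i\in I$, the positive roots outside $\Phi_I$ are non-positive on $\beta_i$, so
\begin{equation}\label{E:two}
\rho_I(\beta_i)\geq\rho(\beta_i)\geq2 .
\end{equation}
In particular, $\rho_I$ lies in the open face $I$.

\subsection{The Lagrangians $L_{I,\tau}$}
Identify $T^*Q=G\times_K\fp$, so that $\Psi[g,v]=gv$, and let $F=T_o^*Q$. Fix $I$ and $\tau$, and abbreviate
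$$
\xi=\tau\rho_I,\qquad L_I=L_{I,\tau},\qquad C=K\xi\subset F,\qquad \fp^\xi=\bigoplus_{\alpha\in\Phi_I}\fp_\alpha .
$$

\begin{lemma}\label{L:geom}
The set $L_I$ is a closed connected Lagrangian. It meets $F$ cleanly along $C$, it fibers over $C$, and $\pi_1(L_I)=\Gamma_I\times\pi_1(C)$. Every $G$-invariant Hamiltonian is constant on $L_I$, and its flow preserves $L_I$.
\end{lemma}

\begin{proof}
By \eqref{E:lie}, $\Psi^{-1}(\xi)$ is the orbit $Q_\xi=G_\xi/K_\xi$ of $[e,\xi]$. Hence $L_I=K\times_{K_\xi}Q_\xi$ is a bundle over $C$, with section $L_I\cap F=C$. Its tangent space at $[e,\xi]$ is the sum of the horizontal $\fp_\xi$ and the vertical $\fp^\xi=T_\xi C$. This gives the dimension and the cleanness. The orbit $Q_\xi$ is isotropic because $\Psi$ is constant on it. The $K$-orbits are $\omega$-orthogonal to $L_I$ because $\Psi(L_I)\subset\fk^\perp$. Thus $L_I$ is Lagrangian. It lies in a single $G$-orbit, and invariant Hamiltonian flows preserve $\Psi$.

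The fiber $Q_\xi$ is a compact symmetric space with maximal flat $T=\fa/\Gamma$ and coroot lattice $\Gamma^0_I$, so $\pi_1(Q_\xi)=\Gamma_I$. The surjection
\begin{equation}\label{E:flat}
K/M\times T\to L_I,\qquad(k,a)\mapsto[k\exp a,\xi]
\end{equation}
is a map of bundles. It is onto on the fundamental groups of the fiber and of the base, the latter because $K_\xi/M$ is connected. So $\pi_1(C)$ acts trivially on $\Gamma_I$.
\end{proof}

\begin{lemma}\label{L:mon}
The Maslov class of $L_I$ is zero on $\pi_1(C)$ and equals $\rho_I$ on $\Gamma_I$. In particular, $L_I$ is $\tau$-monotone.
\end{lemma}

\begin{proof}
Along $C$, the form $p\,dq$ vanishes and $TL_I$ is the sum of a horizontal and a vertical subbundle. So both classes vanish on $\pi_1(C)$. On the loop $t\mapsto[\exp t\beta,\xi]$, with $\beta\in\Gamma$, the integral of $p\,dq$ is $\langle\xi,\beta\rangle=\tau\rho_I(\beta)$. Use $\exp t\beta$ to identify the tangent space of $T^*Q$ along this loop with $\fp\oplus\fp$, the horizontal summand being first. Then $TL_I$ is the sum of the horizontal $\fp_\xi$ and of the tangent vectors generated by $\Ad_{\exp(-t\beta)}\fk_\alpha$, which form the subspaces
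$$
\big\{\big(\sin(\pi\alpha(\beta)t)\,w,\ \pi\alpha(\xi)\cos(\pi\alpha(\beta)t)\,w\big):w\in\fp_\alpha\big\},\qquad\alpha\in\Phi_I .
$$
Each of these is a sum of $m_\alpha$ lines making $\alpha(\beta)$ half-turns in the direction of the harmonic oscillator. The Maslov index is therefore $\rho_I(\beta)$.
\end{proof}

\begin{lemma}\label{L:spin}
If $Q$ is even, then $L_I$ is orientable and $w_2(L_I)$ is the pullback of $w_2(Q)$.
\end{lemma}

\begin{proof}
The Maslov class is even, so $L_I$ is orientable. Let $V$ be the tangent bundle along the fibers $Q_\xi$. Then $TL_I=V\oplus TC$ and the pullback of $TQ$ is $V\oplus\nu$, where $\nu$ has fiber $\fp^\xi$. All these bundles are orientable, by \eqref{E:lie} and \eqref{E:or}. We must show that $w=w_2(\nu)+w_2(TC)$ vanishes.

By Hopf's exact sequence and the K\"unneth formula for $\Gamma_I\times\pi_1(C)$, the group $H_2(L_I;\Z/2)$ is generated by classes coming from $C$, from \eqref{E:flat}, and from $\pi_2(Q_\xi)$. Over $C$ we have $\nu\cong TC$.

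Over $K/M\times T$ we have $TC=\bigoplus E_\alpha$ and $\nu=\bigoplus E_\alpha\otimes\ell_\alpha$. Here $E_\alpha=K\times_M\fp_\alpha$ is orientable, and the line bundle $\ell_\alpha$ on $T$ has holonomy $(-1)^{\alpha(\beta)}$. Either $\ell_\alpha$ is trivial or $m_\alpha$ is even, and $w_1(\ell_\alpha)^2=0$ on a torus. So $E_\alpha\otimes\ell_\alpha$ and $E_\alpha$ have the same $w_1$ and $w_2$.

Finally, $\pi_2(Q_\xi)$ is generated by the totally geodesic spheres $SU(2)/SO(2)$ attached to roots $\delta$ of multiplicity one, see \cite{BS,Tak}. On such a sphere, $TC$ is trivial and $\nu=SU(2)\times_{SO(2)}\fp^\xi$. The complexification of the $SO(2)$-module $\fp^\xi$ is $\bigoplus_{\Phi_I}\fk_\alpha\oplus\fp_\alpha$, which is a complex representation of $SU(2)$. Its weights are the $\alpha(\delta^\vee)$, with multiplicities $m_\alpha$. Thus $w$ evaluates to the sum of the positive numbers among the $m_\alpha\alpha(\delta^\vee)$, $\alpha\in\Phi_I$, and this sum is even.
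\end{proof}

If $Q$ is not even, the minimal Maslov number of $L_I$ can be $1$. The next lemma shows that this causes no bubbling.

\begin{lemma}\label{L:J}
There is a compatible almost complex structure $J_0$, convex at infinity, with the following property. Every non-constant holomorphic disk with boundary on $L_I$, and every non-constant holomorphic strip of finite energy between $F$ and $L_I$, has area at least $2\tau$. The same holds for all sufficiently small perturbations of $J_0$, which may depend on the domain.
\end{lemma}

\begin{proof}
For $s>0$, identify $T^*Q$ with $G_\C/K_\C$ by $[g,v]\mapsto g\exp(-\sqrt{-1}sv)K_\C$. The resulting complex structure is compatible with $d(p\,dq)$, and a multiple of $|p|^2$ is a K\"ahler potential \cite{Szoke}.

Take $i\in I$. By the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{Hel2}, there is an irreducible unitary representation of $G$ whose highest restricted weight $\varpi$ is a positive multiple of the $i$-th fundamental weight, and which has a $K$-fixed vector $u$ with non-zero component of weight $\varpi$. The holomorphic function $\phi_i(gK_\C)=\langle gu,u\rangle$ is positive on $F$. On $L_I$ it is given by
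$$
\phi_i[k\exp a,\xi]=\sum_\nu|u_\nu|^2e^{\pi\sqrt{-1}\,\nu(a)}e^{\pi s\nu(\xi)},
$$
summed over restricted weights. The stabilizer of $\xi$ in $W$ fixes $\varpi$, so $\nu(\xi)<\varpi(\xi)$ for every other weight $\nu$. For large $s$ the term $\nu=\varpi$ dominates. Then $\phi_i$ has no zero on $L_I$, and its winding number on $\beta\in\Gamma_I$ is $\varpi(\beta)/2$.

The boundary of a disk, or of a strip closed up inside $C$, has a class $\beta\in\Gamma_I$, and the area is $\tau\rho_I(\beta)$. By the argument principle applied to the $\phi_i$, the class $\beta$ is a non-negative combination of the $\beta_i$, $i\in I$. Now use \eqref{E:two}. All areas are integer multiples of $\tau$, so the last statement follows from Gromov compactness.
\end{proof}

\section{Wrapped Fukaya categories}\label{S:Fuk}

\subsection{Coefficients and objects}
Extending scalars does not affect the non-vanishing of Floer cohomology, so from now on $\kk$ is algebraically closed. Complexes are $\Z/2\Z$-graded, except in characteristic $2$, where they are ungraded.

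\begin{definition}\label{D:brane}
A {\em $\tau$-monotone brane} is a closed connected $\tau$-monotone Lagrangian $L$ with a local system $E$ of finite dimensional $\kk$-vector spaces, and with the following data.
\begin{enumerate}[(a)]
\item If $\operatorname{char}\kk\neq2$, an orientation and a spin structure relative to the background class $w_2(Q)$.
\item A generic almost complex structure $J_L$ for which $L$ bounds no holomorphic disk of Maslov index $1$. All Floer data agree with $J_L$ on boundary components labeled by $L$.
\end{enumerate}
We require that the curvature $m_0(E)$, the signed sum of the holonomies along Maslov index $2$ disks through a generic point, is zero.
\end{definition}

Condition (b) is no restriction if the minimal Maslov number is at least $2$. For orientable $L$ and $E$ of rank one, the curvature vanishes whenever $HF^*(L,L)\neq0$, because $c_1(T^*Q)=0$, see \cite[Section 3.4]{AD}.

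The index and the asymptotics of a polygon determine its energy, so all counts are finite and no Novikov variable is needed. If $\kk$ is a Novikov field, weighting curves by area amounts to tensoring $E$ with the local system of holonomy $T^{\int p\,dq}$. Thus the branes of \cite{AD} are included.

\subsection{Yoneda functors}
In this subsection $Q$ is any closed simply connected manifold. Let $\W_\tau$ be the wrapped Fukaya category whose objects are the $\tau$-monotone branes and the conormal bundles. We rely on the same foundational result as \cite[Section 3.5]{AD}.

\begin{theorem}[\cite{AbGen,AbFiber,AbLoops,RS}]\label{T:yoneda}
There is a quasi-isomorphism $CW^*(F,F)\simeq\A$, and $F$ split-generates $\W_\tau$. Hence $Y(L)=CW^*(F,L)$ defines a cohomologically full and faithful functor from $\W_\tau$ to perfect right $\A$-modules. It takes $\F_\tau$ to $\mmod_{pr}(\A)$.
\end{theorem}

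Abouzaid proved, over $\Z$, that the open-closed map of $F$ hits the unit. Ritter and Smith extended his generation criterion to monotone Lagrangians. They state it for orientable Lagrangians and local systems of rank one in characteristic zero. What the proof needs from a brane is that the counts are finite and that disk bubbles have index at least $2$, so that bubbles occur in one-dimensional moduli spaces only on constant strips and contribute $m_0$. Both hold under Definition \ref{D:brane}. See \cite{AbNearby,Kon} for local systems of higher rank and for characteristic $2$.

The isomorphism $HW^*(F,F)\cong A:=H_*(\Omega Q;\kk)$ is induced by evaluating half-strips along the zero section. It commutes with continuation maps and is natural under diffeomorphisms of $Q$. We also need its filtered form. Let $H$ be fiberwise uniformly convex and quadratic at infinity, and let $\mathbb S$ be the action functional on $\Omega Q$ of its Legendre transform. Give a chord the action $\int p\,dq-H\,dt$. For a regular value $c$, the isomorphism is compatible with an isomorphism
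\begin{equation}\label{E:AS}
HF^{\leq c}(F,F;H)\cong H_*(\{\mathbb S\leq c\};\kk).
\end{equation}
This is due to Abbondandolo and Schwarz \cite{AS06,AS15}; see \cite{AbLoops} for the comparison with Theorem \ref{T:yoneda}.

Finally, the quadratic Hamiltonian of a product metric is split. With split Floer data, strips and triangles in $T^*(Q\times Q')$ are pairs of such curves in the factors. This gives the K\"unneth formula
\begin{equation}\label{E:kunneth}
HW^*(F\times F',L\times L')\cong HW^*(F,L)\otimes HW^*(F',L')
\end{equation}
as modules over $H_*(\Omega Q)\otimes H_*(\Omega Q')$, for two branes or for two conormal bundles.

\subsection{The homology of the based loop space}
Return to the symmetric space $Q$, and assume \eqref{star} until the end of Section \ref{S:supp}. Let $\Gamma^+=\Gamma\cap\fa^+$. Write $\nu\leq\lambda$ if $\lambda-\nu$ is a non-negative combination of the $\beta_i$.

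The affine Grassmannian of $G_\C$ is the group of polynomial loops $g\colon S^1\to G$ with $g(1)=e$. Its real locus $\Gr_\R$ is the subgroup defined by $g(\bar\zeta)=\theta g(\zeta)$. We use the following facts \cite{Mit,Nad}.
\begin{itemize}
\item (Quillen's theorem.) Sending $g$ to the loop $t\mapsto g(e^{\pi\sqrt{-1}t})o$, $t\in[0,1]$, is a weak equivalence $\Gr_\R\to\Omega Q$.
\item The real loci $S^\lambda$ of the spherical orbits, for $\lambda\in\Gamma^+$, stratify $\Gr_\R$. The stratum $S^\lambda$ is a manifold of dimension $\rho(\lambda)$. It deformation retracts onto the set of loops $\exp(tv)$ with $v\in K\lambda$, which we identify with $K\lambda$. The union $S^{\leq\lambda}$ of the $S^\nu$ with $\nu\leq\lambda$ is the real locus of a Schubert variety.
\item The Schubert cells form a CW decomposition refining the strata. The stratum $S^\lambda$ has $|W\lambda|$ cells, as does the Bruhat decomposition of $K\lambda$.
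\item Multiplication maps $S^{\leq\lambda}\times S^{\leq\nu}$ to $S^{\leq\lambda+\nu}$. This is the convolution map. It is a homeomorphism from an open subset of $S^\lambda\times S^\nu$ onto $S^{\lambda+\nu}$, this subset being the full preimage of $S^{\lambda+\nu}$.
\end{itemize}
Put $A_{\leq\lambda}=H_*(S^{\leq\lambda})$, $A_{<\lambda}=\sum_{\nu<\lambda}A_{\leq\nu}$ and $\gr_\lambda A=A_{\leq\lambda}/A_{<\lambda}$. The next lemma collects essentially known properties of this filtration; compare \cite{BS}, and \cite[Section 6]{BFN} for part (b). Let $\gamma_i$ generate the intersection of $\Gamma^+$ with the $i$-th edge of the chamber.

\begin{lemma}\label{L:A}
\begin{enumerate}[(a)]
\item The Schubert cells give a basis of $A$. There are isomorphisms $\sigma\colon\gr_\lambda A\to H^{\rho(\lambda)-*}(K\lambda)$, which we call the symbol.
\item We have $A_{\leq\lambda}A_{\leq\nu}\subset A_{\leq\lambda+\nu}$ and $\sigma(ab)=\pm\sigma(a)\cup\sigma(b)$, where both factors are pulled back to $K(\lambda+\nu)$.
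\item The class $z_\lambda\in A_{\leq\lambda}$ of degree $\rho(\lambda)$ and symbol $1$ is central, and $z_\lambda z_\nu=\pm z_{\lambda+\nu}$.
\item Put $z_i=z_{\gamma_i}$. If $\alpha_i(\lambda)>\alpha_i(\gamma_i)$, then $A_{\leq\lambda}=z_iA_{\leq\lambda-\gamma_i}+A_{<\lambda}$. In particular, $A$ is finite over $\kk[z_1,\dots,z_r]$.
\item The cohomology of $K(\lambda+\nu)$ is generated, as a module over that of $K\nu$, by classes of degree at most $\dim K_\nu/K_{\lambda+\nu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closure of a Schubert cell is the image of a Bott--Samelson manifold $K_1\times_M\cdots\times_MK_m/M$, under a map of degree one over the cell. The $K_i/M$ are spheres whose tangent spaces are, as $M$-modules, sums of root spaces. By \eqref{star} and \eqref{E:or}, these manifolds are orientable over $\kk$. So the cellular differential vanishes over $\kk$, and the same holds for each $K\lambda$. It follows that $\gr_\lambda A$ is the Borel--Moore homology of $S^\lambda$, and that $S^\lambda$ is orientable over $\kk$. Poincar\'e duality gives (a). The fiber $K_\nu/K_{\lambda+\nu}$ is a subcomplex of $K(\lambda+\nu)$, so restriction to it is onto, and (e) is the Leray--Hirsch theorem.

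For (b), first note that $g(t)h(t)o$ is canonically homotopic to each of the concatenations
\begin{equation}\label{E:htpy}
(ho)*(go)\qquad\text{and}\qquad(go)*(kho),\qquad\text{where }k=g(-1)\in K .
\end{equation}
So multiplication in $\Gr_\R$ induces the Pontryagin product, up to the convention for its order. Now restrict $a\times b$ to the preimage of $S^{\lambda+\nu}$, and observe that the preimage of $k(\lambda+\nu)\in K(\lambda+\nu)$ is $(k\lambda,k\nu)$.

The class $z_\lambda$ spans the top degree of $A_{\leq\lambda}$, which gives the product formula in (c). Since $S^{\leq\lambda}$ is invariant under conjugation by $K$, the classes of positive degree in $H_*(K)$ annihilate $z_\lambda$. Comparing the two loops in \eqref{E:htpy} for $h\in S^{\leq\lambda}$, we see that $z_\lambda$ is graded central. By \eqref{star}, it is central.

In (d), the elements $\lambda$ and $\lambda-\gamma_i$ lie in the same open face, so multiplication by $z_i$ is an isomorphism on symbols. Only finitely many $\lambda$ fail the hypothesis for every $i$.
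\end{proof}

\begin{lemma}\label{L:velocity}
Let $f$ be a $K$-invariant convex function on $\fp$, regarded as a $G$-invariant Lagrangian function on $TQ$. Then its action is at most $f(\lambda)$ on every loop coming from $S^{\leq\lambda}$.
\end{lemma}

\begin{proof}
Let $g\in S^{\leq\lambda}$, with $\zeta=e^{\pi\sqrt{-1}t}$. In a unitary representation of $G$, let $N$ be the least eigenvalue of $\lambda/\pi\sqrt{-1}$. Since $g$ lies in the Schubert variety, $u=\zeta^{-N}g$ is a polynomial in $\zeta$. For each vector $v$, the function $|u(\zeta)v|^2$ is subharmonic on the disk and constant on the circle, so its radial derivative on the circle is non-negative. This says that $u^{-1}\zeta u'\geq0$, that is, $g^{-1}\dot g/\pi\sqrt{-1}\geq N$.

These inequalities, for all representations, mean that $g^{-1}\dot g$ lies in the convex hull of $G\lambda$. By \eqref{E:lie}, its projection to $\fp$ lies in the convex hull of $K\lambda$. This projection is the velocity of the loop, translated to $o$.
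\end{proof}

\section{Floer cohomology computations}\label{S:HF}

\subsection{Invariant Hamiltonians}
Call a smooth $K$-invariant function $f$ on $\fp$ {\em admissible} if its Hessian is positive definite and it has the form $c|v|^2+c'$ outside a compact set. Its Legendre transform $h=f^*$ defines a $G$-invariant Hamiltonian, with flow
$$
[g,\eta]\mapsto[g\exp(t\nabla h(\eta)),\eta].
$$
The chords from $F$ to itself are the lifts of the loops $\exp(tv)o$ with $v\in K\Gamma$. They form Morse--Bott manifolds $K\lambda$, $\lambda\in\Gamma^+$, of action $f(\lambda)$.

\begin{lemma}\label{L:f}
\begin{enumerate}[(a)]
\item For $\lambda\in\Gamma^+$, the infimum of $f(\lambda)+f^*(\xi)$ over admissible $f$ is $\langle\xi,\lambda\rangle$.
\item If $\gamma$ lies in the open face $I$, there is an admissible $f$ with $\nabla f(\gamma)=\xi$.
\item For admissible $f$ and a regular value $c$, the group $HF^{\leq c}(F,F;h)$ maps isomorphically onto $\sum_{f(\lambda)\leq c}A_{\leq\lambda}$. Its Morse--Bott spectral sequence degenerates, and the orientation local systems on the $K\lambda$ are trivial over $\kk$.
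\end{enumerate}
\end{lemma}

\begin{proof}
For $\eta\in\fa^+$, the function $\ell_\eta(v)=\max_k\langle k\eta,v\rangle$ is convex and invariant, and it equals $\langle\eta,v\rangle$ on $\fa^+$. It is a locally uniform limit of admissible functions $f\geq\ell_\eta$: mollify it, add $\varepsilon|v|^2$, and take a regularized maximum with a suitable $c|v|^2-c'$. For $\eta=\xi$, such functions have $f^*(\xi)\leq0$. Together with Young's inequality, this proves (a).

By $K_\gamma$-invariance, the gradients $\nabla f(\gamma)$ lie in $\fa_I$, and they form a convex set. If $\eta$ is in the open face and $f\to\ell_\eta$, then $\nabla f(\gamma)\to\eta$, because $\ell_\eta|_{\fa_I}$ is linear near $\gamma$. A convex set contains every open set that lies in its closure. This proves (b).

By \eqref{E:AS} and Lemma \ref{L:velocity}, the image in (c) contains $\sum_{f(\lambda)\leq c}A_{\leq\lambda}$, which has dimension $\sum_{f(\lambda)\leq c}|W\lambda|$. On the other hand, the cohomology of $K\lambda$ with a local system of rank one has dimension at most $|W\lambda|$, and equality forces the local system to be trivial. So all the inequalities are equalities.
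\end{proof}

\subsection{The Floer module of $L_I$}
Give $L_I$ the local system $\kk[\Gamma_I]$, and a generic almost complex structure close to the one in Lemma \ref{L:J}. If $\operatorname{char}\kk\neq2$, Lemma \ref{L:spin} provides a relative spin structure. Since $L_I$ retracts to $C$, we can choose it so that the orientation local system of the clean intersection $F\cap L_I=C$ is trivial.

We use the Morse--Bott model of \cite[Section 3.2]{Sei}, as in \cite[Section 3.2]{AD}. Then
$$
CF^*(F,L_I;\kk[\Gamma_I])=C^*(C)\otimes\kk[\Gamma_I],
$$
where $C^*(C)$ is a Morse cochain complex with a single generator $\one$ in degree zero. The cover of $L_I$ with deck group $\Gamma_I$ is exact and graded, by Lemma \ref{L:mon}. So generators have an action and an integer homological degree, which we normalize by
\begin{equation}\label{E:deg}
\operatorname{action}(xe^\beta)=\tau\rho_I(\beta),\qquad\deg(xe^\beta)=\rho_I(\beta)-|x| .
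\end{equation}
Here $|x|$ is the Morse cohomological degree.

The differential is the Morse differential plus contributions from non-constant strips. By Lemma \ref{L:J}, these lower the action by at least $2\tau$. Since they lower the degree by one, they lower $|x|$. Hence $\one$ is closed. The square of the differential is multiplication by the curvature, so the curvature is zero. In particular, each character $\chi\colon\Gamma_I\to\kk^*$ defines a brane $(L_I,\chi)$.

Denote the cohomology of this complex by $B$. It is a $\Z$-graded right $A$-module, with a commuting action of $\kk[\Gamma_I]$. In each degree the action filtration is finite, and its spectral sequence starts from $H^*(C)\otimes\kk[\Gamma_I]$.

\begin{proposition}\label{P:floer}
\begin{enumerate}[(a)]
\item If $a\in A_{\leq\lambda}$, then $\one\cdot a$ is represented by a cycle of action at most $\tau\rho_I(\lambda)$.
\item The spectral sequence degenerates. If $\gamma\in\Gamma$ lies in the open face $I$, then taking the part of $\one\cdot a$ of action $\tau\rho_I(\gamma)$ defines an isomorphism
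$$
\gr_\gamma A\to H^*(C)e^\gamma .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be admissible, and let $H=h-h(\xi)$. This Hamiltonian vanishes on $L_I$, and its flow $\varphi^t$ preserves $L_I$. The Floer complexes of $(F,L_I)$ for the Hamiltonians $sH$, $s\in[0,1]$, therefore have the same generators with the same actions. The continuation map between them preserves the action filtration and is an isomorphism on the first page. We use it to identify them.

The product with a chord of $H$ counts holomorphic triangles with boundary on $(\varphi^1F,F,L_I)$. The energy of a triangle is the sum of the actions of the inputs minus the action of the output. By Lemma \ref{L:f}(c), a class $a\in A_{\leq\lambda}$ is represented by chords of action at most $f(\lambda)+h(\xi)$. Part (a) follows from Lemma \ref{L:f}(a), because all actions in \eqref{E:deg} lie in $\tau\Z$.

For (b), choose $f$ with $\nabla f(\gamma)=\xi$, so that $\nabla h(\xi)=\gamma$. The manifold of chords indexed by $\gamma$ is then $C$ itself, and its action is $f(\gamma)+h(\xi)=\tau\rho_I(\gamma)$. Take an input of action at most $\tau\rho_I(\gamma)$. Only triangles of zero energy contribute to the part of the output that has this action. These are the constant maps to $\varphi^1F\cap F\cap L_I=C$.

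We check that the constant triangles are regular. At $[e,\xi]$, the three tangent spaces are the direct sums of $T_\xi C$ with the following subspaces of $\fp_\xi\oplus\fp_\xi$:
$$
T\varphi^1F:\ \{(Sw,w)\},\qquad TF:\ \{(0,w)\},\qquad TL_I:\ \{(w,0)\}.
$$
Here $S>0$ is the Hessian of $h$ on $\fp_\xi$. The first formula holds because $\exp(\gamma+w)=\exp(\gamma)\exp(w)$ for $w\in\fp_\xi$. This is the configuration formed by a positively wrapped fiber, a fiber and the zero section in $T^*\fp_\xi$, where the constant triangle computes the action of the unit. Its index is zero. So the linearized operator at a constant triangle has index $\dim C$. By Stokes' theorem, the elements of its kernel have zero energy, so the kernel is $T_\xi C$. The operator is therefore surjective.

The constant triangles thus give the cup product on $C$. Under the identification above, the boundary of the triangle on $L_I$ follows the chord $\varphi^t[e,\xi]$, which has class $\gamma$. Consequently, taking the top part of $\one\cdot a$ maps the summand $H^*(C)$ in the Morse--Bott spectral sequence for $(F,F)$ isomorphically to $H^*(C)e^\gamma$. It vanishes on the other summands of action at most $\tau\rho_I(\gamma)$.

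By Lemma \ref{L:f}(c), every class in that summand is the top part of a cycle. So all of $H^*(C)e^\gamma$ survives, and the spectral sequence for $B$ degenerates by $\kk[\Gamma_I]$-linearity. We obtain a surjection
$$
\sum_{f(\lambda)\leq f(\gamma)}A_{\leq\lambda}\to H^*(C)e^\gamma .
$$
If $\lambda\neq\gamma$ and $f(\lambda)\leq f(\gamma)$, strict convexity gives $\langle\xi,\lambda\rangle<\langle\xi,\gamma\rangle$. By (a), the map vanishes on these $A_{\leq\lambda}$. It therefore induces a surjection from $\gr_\gamma A$, which is an isomorphism for dimension reasons.
\end{proof}

Three consequences will be used below.
\begin{enumerate}[(B1)]
\item If $\gamma\in\Gamma$ is in the open face $I$ and $a_1,\dots,a_s$ are the Schubert classes of the cells in $S^\gamma$, then the $\one\cdot a_b$ form a basis of $B$ over $\kk[\Gamma_I]$.
\item For such $\gamma$ we have $\one\cdot z_\gamma=ce^\gamma\one$, with $c\in\kk^*$. Since $z_\gamma$ is central, it acts on all of $B$ by $ce^\gamma$.
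\item For every character $\chi$, we have $HF^*(F,(L_I,\chi))=B\otimes_\chi\kk$. This has the dimension of $H^*(C)$, and so it is non-zero.
\end{enumerate}
For (B2), note that $\deg z_\gamma=\rho_I(\gamma)$, so by \eqref{E:deg} the class $\one\cdot z_\gamma$ has no terms of lower action. For (B3), the cycles representing the basis in (B1) specialize to cycles whose leading terms form a basis of $H^*(C)$.

\section{Supports of the Floer modules}\label{S:supp}

Let $Z$ be the center of $A$. By Lemma \ref{L:A}(d), it is a finitely generated algebra and $A$ is a finite $Z$-module.

\begin{theorem}\label{T:supp}
Assume \eqref{star}. Let $\fq$ be a maximal ideal of $Z$, and put $I=\{i:z_i\notin\fq\}$. Then $\fq$ lies in the support of $HF^*(F,(L_{I,\tau},\chi))$ for some character $\chi$ of $\Gamma_I$.
\end{theorem}

Fix this $I$, and set
$$
\gamma=\sum_{i\in I}\gamma_i,\qquad z=z_\gamma,\qquad\hat A=A[z^{-1}],\qquad\rho'=\rho-\rho_I .
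$$
Then $z\notin\fq$, and $B$ is an $\hat A$-module by (B2). Let $a_1,\dots,a_s$ be as in (B1); one of them is $\pm z$. The function $\rho'$ is non-negative on $\Gamma^+$, vanishes on $\fa_I$, and is positive on $\beta_j$ for $j\notin I$.

Define the {\em weight} of a Schubert class $a$ in $S^\lambda$ as
$$
\rho_I(\lambda)-\deg a=\deg\sigma(a)-\rho'(\lambda).
$$
Let $V_w\subset A$ be spanned by the Schubert classes of weight at most $w$. Since $\rho_I$ is monotone for the order on $\Gamma^+$, a homogeneous $a\in A_{\leq\lambda}$ lies in $V_{\rho_I(\lambda)-\deg a}$. Hence $V_wV_{w'}\subset V_{w+w'}$. The class $z$ has weight zero, and we put $\hat V_w=V_w[z^{-1}]$.

By Proposition \ref{P:floer}(a) and \eqref{E:deg}, a class $a\in V_w$ sends $\one$ to a combination of generators with $|x|\leq w$. So there is a ring homomorphism
$$
\epsilon\colon\hat V_0\to\kk[\Gamma_I],\qquad\one\cdot y=\epsilon(y)\one,
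$$
and it vanishes on $\hat V_{-1}$. Let $\fm$ be its kernel.

\begin{lemma}\label{L:div}
Let $a\in A_{\leq\lambda}$ be homogeneous. Then
$$
az^2=\sum_by_ba_b+a',
$$
where $y_b\in V_0$ and $a'$ is a combination of Schubert classes of degree $\deg(az^2)$. Each of these classes lies in a stratum $S^\nu$ such that either
\begin{enumerate}[(i)]
\item $\rho_I(\nu)<\rho_I(\lambda+2\gamma)$, or
\item $\nu\equiv\lambda+2\gamma$ modulo $\Gamma^0_I$, and $\rho'(\nu)<\rho'(\lambda)$.
\end{enumerate}
If $\alpha(\lambda)\geq2$ for some root $\alpha\notin\Phi_I$, one can take $y_b\in V_{-1}$.
\end{lemma}

\begin{proof}
The orbits $K(\lambda+2\gamma)$ and $K(\lambda+\gamma)$ are the same homogeneous space. It fibers over $K\gamma$, with fiber of dimension
$$
d=\sum_{\alpha\notin\Phi_I,\ \alpha(\lambda)>0}m_\alpha\ \leq\sum_{\alpha\notin\Phi_I,\ \alpha(\lambda)>0}m_\alpha\alpha(\lambda)=\rho'(\lambda).
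$$
The inequality is strict under the last hypothesis of the lemma. By Lemma \ref{L:A}(b) and (e), the symbol of $az^2$ is that of $\sum y_ba_b$, for homogeneous $y_b\in A_{\leq\lambda+\gamma}$ whose symbols have degree at most $d$. These $y_b$ lie in $V_{d-\rho'(\lambda)}$. The difference $a'$ lies in $A_{<\lambda+2\gamma}$. For $\nu<\lambda+2\gamma$, case (i) holds if $\lambda+2\gamma-\nu$ involves some $\beta_i$ with $i\in I$, and case (ii) holds otherwise.
\end{proof}

\begin{lemma}\label{L:span}
We have $\hat A=\sum_b\hat V_0\,a_b$.
\end{lemma}

\begin{proof}
The right side contains $\hat V_0$. For a Schubert class of positive weight in $S^\lambda$, apply Lemma \ref{L:div}, and argue by lexicographic induction on the weight and on $\rho'(\lambda)\geq0$.
\end{proof}

\begin{lemma}\label{L:nil}
There is an $N$ such that $\fm^N\subset\hat V_{-1}\hat A$.
\end{lemma}

\begin{proof}
Put $\mathfrak j=\hat V_0\cap\hat V_{-1}\hat A$. This is a two-sided ideal of $\hat V_0$, and $\hat V_{-1}\subset\mathfrak j\subset\fm$.

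For $\beta\in\Gamma_I$, let $U_\beta$ be spanned by the elements $az^{-m}$ such that $a\in A_{\leq\lambda}$ has degree $\rho_I(\lambda)$, for some $\lambda$ with $\lambda-m\gamma$ in the class $\beta$. Then
$$
U_\beta U_{\beta'}\subset U_{\beta+\beta'},\qquad\hat V_0=\hat V_{-1}+\sum_\beta U_\beta .
$$
The lattice $\Gamma\cap\fa_I$ embeds in $\Gamma_I$ with finite index, which we call $N$. For $\beta$ in this lattice, define $z_\beta=z_{\beta+m\gamma}z^{-m}$, with $m$ large. This is well defined up to sign, and $\epsilon(z_\beta)\in\kk^*e^\beta$ by (B2). We claim that
\begin{equation}\label{E:U}
U_\beta\subset\kk z_\beta+\mathfrak j\qquad\text{for }\beta\in\Gamma\cap\fa_I .
\end{equation}

Take a spanning element $az^{-m}$, and argue by induction on $\rho'(\lambda)$. If $\lambda\in\fa_I$, then $\lambda=\beta+m\gamma$ and $\deg a=\rho(\lambda)$, so $a\in\kk z_\lambda$. Otherwise, $\lambda-\beta-m\gamma$ is a non-zero element of $\Gamma_I^0$. This is the coroot lattice of the roots that vanish on $\fa_I$, and it contains no non-zero minuscule element. So $\alpha(\lambda)\geq2$ for some $\alpha\notin\Phi_I$. Lemma \ref{L:div} now gives $az^2\equiv a'$ modulo $\mathfrak j$. The terms of $a'$ of type (i) lie in $V_{-1}$, and the induction hypothesis applies to those of type (ii). This proves \eqref{E:U}.

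For any $\beta\in\Gamma_I$ and $y\in U_\beta$, it follows that $\epsilon(y)^N\in\kk e^{N\beta}$. The units of $\kk[\Gamma_I]$ are monomials, so $\epsilon(y)\in\kk e^\beta$. Therefore
$$
\fm=\hat V_{-1}+\sum_\beta(\fm\cap U_\beta).
$$
Consider a product of $N$ elements, each in some $\fm\cap U_\beta$. By the pigeonhole principle, it has a non-empty consecutive subproduct whose total class lies in $\Gamma\cap\fa_I$. Since $\epsilon$ vanishes on this subproduct, \eqref{E:U} shows that it lies in $\mathfrak j$. Hence $\fm^N\subset\mathfrak j$.
\end{proof}

\begin{lemma}\label{L:deep}
For large $m$, we have $V_{-m}\subset\sum_{j\notin I}z_jA$.
\end{lemma}

\begin{proof}
A Schubert class in $S^\lambda$ of weight at most $-m$ has $\rho'(\lambda)\geq m$. The function $\rho'$ is a combination of the $\alpha_j$ with $j\notin I$. So if $m$ is large, then $\alpha_j(\lambda)>\alpha_j(\gamma_j)$ for one such $j$. By Lemma \ref{L:A}(d), the class is congruent modulo $z_jA$ to an element of $A_{<\lambda}$ of the same degree. That element is again in $V_{-m}$, and we conclude by induction on $\lambda$.
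\end{proof}

\begin{proof}[Proof of Theorem \ref{T:supp}]
Suppose that $x\in Z$ annihilates $B$. By Lemma \ref{L:span}, write $x=\sum y_ba_b$ with $y_b\in\hat V_0$. Then
$$
0=\one\cdot x=\sum\epsilon(y_b)\,(\one\cdot a_b).
$$
By (B1), all $y_b$ lie in $\fm$, so $x\in\fm\hat A$. Since $x$ is central, $x^n\in\fm^n\hat A$ for all $n$. Lemma \ref{L:nil} gives $x^N\in\hat V_{-1}\hat A$, and by centrality again $x^{Nm}\in\hat V_{-m}\hat A$. By Lemma \ref{L:deep}, there are $n$ and $l$ such that $x^nz^l\in\fq A$. Since $A$ is a finite faithful $Z$-module, $\fq A\cap Z=\fq$. As $z\notin\fq$, we get $x\in\fq$.

By (B1) and (B2), the module $B$ is finitely generated over $Z[z^{-1}]$. We have shown that its annihilator is contained in $\fq Z[z^{-1}]$, so $B/\fq B\neq0$ by Nakayama's lemma. This quotient is a finitely generated $\kk[\Gamma_I]$-module, and hence it has a non-zero fiber at some character $\chi$. The theorem follows from (B3).
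\end{proof}

\section{Generation of categories of modules}\label{S:gen}

In this section, $Q=G/H$ is any simply connected homogeneous space of a simply connected compact group $G$. We do not assume \eqref{star}. The arguments follow the pattern of the Hopkins--Neeman classification of thick subcategories \cite{Nee}.

We view $\A$-modules as local systems of complexes on $Q$. Thus proper modules have tensor products and duals, and the unit is the trivial module $\kk$. Write $\langle\X\rangle$ for the subcategory split-generated by $\X$.

\subsection{Supports}
By Bott's theorem \cite{Bott}, $R=H_*(\Omega G;\kk)$ is a finitely generated commutative Hopf algebra in even degrees. The Serre spectral sequence of $\Omega G\to\Omega Q\to H$ shows that $A$ is a finite $R$-module.

The group $\Omega G$ acts pointwise on the space of paths in $Q$, and this action fixes the endpoints. Chains on this path space, as a local system on $Q\times Q$, form the diagonal $\A$-bimodule. So each $x\in R$ defines an endomorphism of the diagonal bimodule, and hence of every module $\M$. On $H^*\M$ this endomorphism is multiplication by $x$. In particular, $R$ maps to the center of $A$.

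Maximal ideals of $R$ correspond to homomorphisms $R\to\kk$. These form a group, whose identity $\fq_0$ is the augmentation. For a perfect module $\M$, let $\supp\M$ be the set of maximal ideals in the support of the finite $R$-module $H^*\M$. It is contained in $\supp\A$.

\begin{lemma}\label{L:ghost}
Every proper module is perfect, and is a finite direct sum of modules each of which is supported at one point. A composition of $\dim Q+1$ morphisms that vanish on cohomology is zero.
\end{lemma}

\begin{proof}
The skeleta of $Q$ filter any module $\M$ with $\dim Q+1$ layers. Each layer is a finite sum of shifts of the free module $H^*\M\otimes\A$. This gives perfection. A morphism out of a free module is zero if it vanishes on cohomology, so the last statement follows by induction on the layers.

A proper module now has a finite dimensional algebra of endomorphisms. It is therefore a finite sum of modules whose algebras of even endomorphisms are local. On such a summand, each $x\in R$ acts as a scalar plus a nilpotent.
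\end{proof}

Given generators $x_1,\dots,x_m$ of a maximal ideal $\fq$, let $\M\kos\fq\in\langle\M\rangle$ be obtained by taking the cones of $x_1,\dots,x_m$ in turn. This is the tensor product of $\M$ with a bimodule $\A\kos\fq$. If $\M$ is perfect, the long exact sequences and Nakayama's lemma give
\begin{equation}\label{E:kos}
\supp(\M\kos\fq)=\supp\M\cap\{\fq\}.
\end{equation}
In particular, $\M\kos\fq$ is then proper.

\begin{lemma}\label{L:unip}
If $\N$ is proper and supported at $\fq_0$, then $\N\in\langle\kk\rangle$.
\end{lemma}

\begin{proof}
Choose homogeneous generators of $\fq_0$. The bimodule $\A\kos\fq_0$ is then $\Z$-graded, with finite dimensional cohomology. Since $Q\times Q$ is simply connected, its Postnikov tower expresses it as a finite extension of shifts of the trivial bimodule. As $\N\otimes_\A\kk$ is finite dimensional, we get $\N\kos\fq_0\in\langle\kk\rangle$.

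Each $x\in\fq_0$ acts nilpotently on $H^*\N$, hence nilpotently on $\N$ by Lemma \ref{L:ghost}. So $\N$ is a summand of the cone of a power of $x$, which is an iterated extension of cones of $x$. Repeating this for each generator gives $\N\in\langle\N\kos\fq_0\rangle$.
\end{proof}

\begin{proposition}\label{P:thick}
Let $\X$ be perfect and $\M$ proper. If $\supp\M\subset\supp\X$, then $\M\in\langle\X\rangle$. If the two supports intersect, then $\Ext^*(\X,\M)\neq0$.
\end{proposition}

\begin{proof}
For the first statement, by Lemma \ref{L:ghost} we may assume that $\supp\M=\{\fq\}$. Replacing $\X$ by $\X\kos\fq$, we may assume by \eqref{E:kos} that $\X$ is proper and non-zero, with support $\{\fq\}$. The algebra $R$ acts on the cohomology of duals and tensor products through its antipode and coproduct. So $\X^\vee\otimes\M$ and $\X\otimes\X^\vee$ are supported at $\fq^{-1}\fq=\fq_0$.

Complete the coevaluation map to an exact triangle
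$$
\N\to\kk\to\X\otimes\X^\vee .
$$
Then $\N$ is supported at $\fq_0$. The coevaluation is injective on cohomology, so $\N\to\kk$ vanishes on cohomology. By Lemma \ref{L:ghost}, the composition
$$
\M\otimes\N^{\otimes(n+1)}\to\M\otimes\N^{\otimes n}\to\cdots\to\M,\qquad n=\dim Q,
$$
is zero, and $\M$ is a summand of its cone. The cones of the individual maps are $\X\otimes(\X^\vee\otimes\M\otimes\N^{\otimes i})$. The factor in parentheses lies in $\langle\kk\rangle$ by Lemma \ref{L:unip}, so these cones lie in $\langle\X\rangle$.

If the supports intersect, the first statement shows that some non-zero summand $\M'$ of $\M$ lies in $\langle\X\rangle$. Since $\Ext^*(\M',\M)\neq0$, the second statement follows.
\end{proof}

\subsection{Generation of the Fukaya category}

\begin{proof}[Proof of Theorem \ref{T:gen}]
A point of $\supp\A$ generates a proper ideal of the center $Z$, and so it lies under a maximal ideal of $Z$. By Theorem \ref{T:supp}, it belongs to the support of some $Y(L_{I,\tau},\chi)$. The support of a proper module is a finite subset of $\supp\A$. Proposition \ref{P:thick} therefore shows that the modules $Y(L_{I,\tau},\chi)$ split-generate $\mmod_{pr}(\A)$. Since $Y$ is full and faithful by Theorem \ref{T:yoneda}, this gives both the generation statement and the quasi-equivalence. The objects $(L_{I,\tau},\chi)$ are non-zero by (B3).
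\end{proof}

\section{Non-displaceability in arbitrary characteristic}\label{S:any}

\begin{proof}[Proof of the first part of Theorem \ref{T:main}]
Now $Q=G/K$ and $\kk$ are arbitrary. By Theorem \ref{T:yoneda} we have $Y(L)\neq0$. Choose a point $\fq\in\supp Y(L)$.

The group $G$ is itself a symmetric space. All its root multiplicities are $2$, so it is even, and its loop homology is the commutative ring $R$. By Theorem \ref{T:supp}, one of our Lagrangians in $T^*G$ supports a $\tau$-monotone brane $L'$ with $\fq^{-1}\in\supp Y(L')$. In the right trivialization of $T^*G$,
\begin{equation}\label{E:LG}
L'=\{(g,\eta):\eta\in\mathcal O,\ \Ad_g\eta=\eta\}
\end{equation}
for an adjoint orbit $\mathcal O\subset\fg$. Normalize the roots $\delta$ of $G$ so that $\ad(v)$ has eigenvalues $\pi\sqrt{-1}\,\delta(v)$. The restricted roots of the symmetric space $G$ are then the $\delta/2$. So the elements of $\mathcal O$ satisfy
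\begin{equation}\label{E:O}
\eta=\tau\sum_{\delta(\eta)>0}\delta
\end{equation}
for any Cartan subalgebra containing $\eta$. The same holds for $-\mathcal O$.

We apply Section \ref{S:gen} to $G\times Q$, which is homogeneous under $G\times G$. By \eqref{E:kunneth}, the support of the brane $L'\times L$ contains $(\fq^{-1},\fq)$.

Let $N\subset T^*(G\times Q)$ be the conormal bundle of the submanifold $\{(g,go):g\in G\}$. It is the image of the product of the zero section of $T^*G$ with $F$, under the lift of the diffeomorphism $(g,q)\mapsto(g,gq)$. By \eqref{E:kunneth} and naturality, $H^*Y(N)\cong A$, where $H_*(\Omega(G\times Q))$ acts through the map induced by $(g,q)\mapsto g^{-1}q$. Thus $x\otimes x'\in R\otimes R$ acts as $\bar xx'$, where $\bar x$ is the antipode of $x$. Since $\fq\in\supp\A$, the support of $Y(N)$ also contains $(\fq^{-1},\fq)$. Proposition \ref{P:thick} and Theorem \ref{T:yoneda} give
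$$
HF^*(N,L'\times L)\neq0 .
$$

Let $\varphi$ be a Hamiltonian diffeomorphism of $T^*Q$. Then $N$ intersects $L'\times\varphi(L)$. An intersection point consists of $(g,\eta)\in L'$ and $y\in\varphi(L)\cap T^*_{go}Q$ with $\eta+\Psi(y)=0$. We have $\Psi(y)\in\Ad_g\fp$, and $\Ad_g$ fixes $\Psi(y)$ by \eqref{E:LG}. Hence
$$
\Psi(y)\in\fp\cap(-\mathcal O).
$$
By \eqref{E:lie}, this set is a single orbit $K\xi$ with $\xi\in\fa^+$, and $\xi$ does not depend on $\varphi$. Let $I$ be the open face containing $\xi$. Apply \eqref{E:O} to $\xi$ in a Cartan subalgebra containing $\fa$, and project to $\fa$. Each restricted root $\alpha$ is the restriction of $m_\alpha$ roots of $G$, so $\xi=\tau\rho_I$. Therefore $y\in\varphi(L)\cap L_{I,\tau}$.
\end{proof}

\begin{remark}
Only the last paragraph used that $Q$ is symmetric. For any simply connected compact homogeneous space $G/H$, the same proof shows that a $\tau$-monotone brane with non-zero Floer cohomology is non-displaceable from $\Psi^{-1}(\mathcal O\cap\mathfrak h^\perp)$, for one of the finitely many adjoint orbits $\mathcal O$ satisfying \eqref{E:O}. These compact sets need not be Lagrangian.
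\end{remark}

\begin{thebibliography}{BFN18}

\bibitem[AS06]{AS06} A. Abbondandolo and M. Schwarz, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. 59 (2006).

\bibitem[AS15]{AS15} A. Abbondandolo and M. Schwarz, \emph{The role of the Legendre transform in the study of the Floer complex of cotangent bundles}, Comm. Pure Appl. Math. 68 (2015).

\bibitem[Ab10]{AbGen} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).

\bibitem[Ab11]{AbFiber} M. Abouzaid, \emph{A cotangent fibre generates the Fukaya category}, Adv. Math. 228 (2011).

\bibitem[Ab12a]{AbLoops} M. Abouzaid, \emph{On the wrapped Fukaya category and based loops}, J. Symplectic Geom. 10 (2012).

\bibitem[Ab12b]{AbNearby} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012).

\bibitem[AD20]{AD} M. Abouzaid and L. Diogo, \emph{Monotone Lagrangians in cotangent bundles of spheres}, arXiv:2011.13478.

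\bibitem[AF08]{AF} P. Albers and U. Frauenfelder, \emph{A nondisplaceable Lagrangian torus in $T^*S^2$}, Comm. Pure Appl. Math. 61 (2008).

\bibitem[BCL21]{BCL} H. Bae, C. H. Chow and N. C. Leung, \emph{Applications of the theory of Floer to symmetric spaces}, arXiv:2103.00382.

\bibitem[BL21]{BL} H. Bae and N. C. Leung, \emph{Peterson conjecture via Lagrangian correspondences and wonderful compactifications}, arXiv:2102.03103.

\bibitem[Bo58]{Bott} R. Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. 5 (1958).

\bibitem[BS58]{BS} R. Bott and H. Samelson, \emph{Applications of the theory of Morse to symmetric spaces}, Amer. J. Math. 80 (1958).

\bibitem[BFN18]{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[BP26]{BP} J. Brendel and A. Piccirilli, \emph{Lagrangian tori in the three-dimensional quadric and mirror symmetry}, arXiv:2611.10108.

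\bibitem[FSS08]{FSS} K. Fukaya, P. Seidel and I. Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. 172 (2008).

\bibitem[He78]{Hel} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[He84]{Hel2} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[Ko17]{Kon} M. Konstantinov, \emph{Higher rank local systems in Lagrangian Floer theory}, arXiv:1701.03624.

\bibitem[Kr13]{Kragh} T. Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M. Abouzaid, Geom. Topol. 17 (2013).

\bibitem[LS10]{LS} T. Lam and M. Shimozono, \emph{Quantum cohomology of $G/P$ and homology of affine Grassmannian}, Acta Math. 204 (2010).

\bibitem[Lo69]{Loos} O. Loos, \emph{Symmetric spaces II}, Benjamin, 1969.

\bibitem[Mi88]{Mit} S. Mitchell, \emph{Quillen's theorem on buildings and the loops on a symmetric space}, Enseign. Math. 34 (1988).

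\bibitem[Na05]{Nad} D. Nadler, \emph{Perverse sheaves on real loop Grassmannians}, Invent. Math. 159 (2005).

\bibitem[Ne92]{Nee} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[OU16]{OU} J. Oakley and M. Usher, \emph{On certain Lagrangian submanifolds of $S^2\times S^2$ and $\mathbb{C}P^n$}, Algebr. Geom. Topol. 16 (2016).

\bibitem[RS17]{RS} A. Ritter and I. Smith, \emph{The monotone wrapped Fukaya category and the open-closed string map}, Selecta Math. 23 (2017).

\bibitem[Se14]{Sei} P. Seidel, \emph{Abstract analogues of flux as symplectic invariants}, M\'em. Soc. Math. Fr. 137 (2014).

\bibitem[Sz91]{Szoke} R. Sz\H{o}ke, \emph{Complex structures on tangent bundles of Riemannian manifolds}, Math. Ann. 291 (1991).

\bibitem[Ta64]{Tak} M. Takeuchi, \emph{On the fundamental group and the group of isometries of a symmetric space}, J. Fac. Sci. Univ. Tokyo Sect. I 10 (1964).

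\end{thebibliography}

\end{document}
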